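\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\EH}{EH}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\id}{id}

\title{The bounded cohomology algebra\\of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group, for instance the fundamental group of a closed negatively curved manifold. We show that, in positive degrees, the real bounded cohomology algebra of $\Gamma$ is the direct product of $\HH^{\geq2}(\Gamma)$ and the bounded cohomology algebra of the free group of rank two. The isomorphism is bi-Lipschitz in every degree. Thus the exact bounded cohomology of $\Gamma$, with its cup product, does not depend on $\Gamma$. We deduce that finitely generated non-abelian free groups, closed hyperbolic surfaces and closed hyperbolic $3$-manifolds all have isomorphic bounded cohomology algebras.
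\end{abstract}

\section{Introduction}

The bounded cohomology of a negatively curved manifold is much larger than its ordinary cohomology. The comparison map $c\colon\HH_b^k(M)\to\HH^k(M)$ is onto for $k\geq2$, as it is for every hyperbolic group \cite{Min}, and the difficulty lies in its kernel, the \emph{exact} bounded cohomology $\EH_b^k(M)$. The cup product has mostly been studied on explicit families of classes. For free groups these come from Brooks quasi-morphisms and their generalizations; see \cite{BM}, \cite{Heu}, \cite{FF} and \cite{AB}.

For manifolds they come from differential forms. Let $M$ be compact and negatively curved, with convex (possibly empty) boundary. Integrating a closed form $\psi$ of degree at least $2$ over geodesically straight simplices gives a bounded cocycle $c_\psi$. In degree at least $3$ its class depends only on $[\psi]\in\HH^\bullet(M)$, and we denote it by $\hat I_b([\psi])$. In degree $2$, exact forms give non-trivial classes \cite{BG,BFMSS}, and Marasco \cite{Mar} proved the following:

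\begin{thm}\label{marasco}
If $\xi$ is an exact $2$-form on $M$, then $[c_\xi]\cup\alpha=0$ for every $\alpha\in\HH_b^k(M)$ with $k\geq1$.
\end{thm}

Bucher and Frigerio \cite{BF} obtained the same conclusion for volume classes. Frigerio and Milizia \cite{FM} showed that integration over barycentric simplices is multiplicative on forms of degree at least $3$.

In this paper we determine the whole algebra $\HH_b^\bullet(M)$, up to one factor which is the same for all $M$. Coefficients are real unless otherwise stated, and $F_2$ is the free group of rank two.

\begin{thmA}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group. There is an isomorphism of graded algebras
$$\HH_b^{>0}(\Gamma)\;\cong\;\HH^{\geq2}(\Gamma)\times\HH_b^{>0}(F_2)$$
whose first component is the comparison map. In each degree it is bi-Lipschitz for the $\ell^\infty$ seminorms.
\end{thmA}

On the right, multiplication is componentwise. The theorem applies to every $M$ as above with non-cyclic fundamental group. It gives $\EH_b^k(M)\cong\HH_b^k(F_2)$ for all $k>0$, and so $\HH_b^k(M)\cong\HH_b^k(F_2)$ for $k>\dim M$. It also shows that the ordinary cohomology algebra of $M$ determines the bounded one. In low dimensions the first factor can be absorbed by the second:

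\begin{cor}\label{low}
If moreover $\HH^k(\Gamma)=0$ for all $k\geq4$, then $\HH_b^\bullet(\Gamma)\cong\HH_b^\bullet(F_2)$ as graded algebras, by an isomorphism which is bi-Lipschitz in each degree. This holds for finitely generated non-abelian free groups and for the fundamental groups of closed hyperbolic manifolds of dimension $2$ or $3$.
\end{cor}

The isomorphisms are not canonical, and we do not describe $\HH_b^\bullet(F_2)$ itself. The Main Theorem does show that $\EH_b^k(\Gamma)$ vanishes, or is Hausdorff, for one $\Gamma$ if and only if this holds for all of them. The same is true of the triviality of the cup product on $\EH_b^\bullet(\Gamma)$.

For manifolds, the splitting of the first factor can be seen with forms:

\begin{thm}\label{forms}
Let $\psi$ be a closed form of degree at least $2$ on $M$ and let $\alpha\in\HH_b^k(M)$, $k\geq1$. Then
$$[c_\psi]\cup\alpha=\hat I_b\big([\psi]\cup c(\alpha)\big).$$
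\end{thm}

This contains Theorem \ref{marasco}. It also gives $[c_\psi]\cup[c_{\psi'}]=[c_{\psi\wedge\psi'}]$ for all closed forms of degree at least $2$, which confirms, for the geodesic straightening, the expectation of \cite[Section 1.1]{FM}.

The closest earlier result to the Main Theorem is the surjection $\EH_b^k(\Gamma)\to\HH_b^k(F_2)$ of Hull and Osin \cite{HO} for $k=2$, and of Frigerio, Pozzetti and Sisto \cite{FPS} in general. We show that such a surjection splits off a direct factor of the algebra. The tool is a projection formula (Lemma \ref{proj}), which is an abstract version of the argument in \cite{Mar}. The harder step goes the other way: we code the geodesics of $\Gamma$ by words and show that $\EH_b^\bullet(\Gamma)$ is a direct factor of the bounded cohomology algebra of a free group. We conclude with Pe{\l}czy\'nski's decomposition method \cite{Pel} from Banach space theory.

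\section{Preliminaries}

\subsection{Bounded cohomology and direct factors}

For a set $X$, let $\CC_\bullet(X)$ be the real chain complex with basis $X^{n+1}$ in degree $n$, with the $\ell^1$ norm. We write $\langle x,y\rangle=\frac12\big((x,y)-(y,x)\big)$.

Let $V$ be one of the Banach algebras $\R$ and $\ell^\infty=\ell^\infty(\mathbb N)$, on which all groups act trivially. For a group $G$, the bounded invariant $V$-valued cochains on $\CC_\bullet(G)$ compute $\HH_b^\bullet(G;V)$; see \cite{Fri}. We set
$$A(G;V)=\ker\big(\HH_b^\bullet(G;V)\to\HH^\bullet(G;V)\big),\qquad A(G)=A(G;\R).$$
This is concentrated in degrees at least $2$, and it equals $\HH_b^{>0}(G;V)$ if $G$ is free. Since $\ell^\infty\cong\ell^\infty\times\ell^\infty\cong\R\times\ell^\infty$, we have
\begin{equation}\label{swindle}
A(G;\ell^\infty)\cong A(G;\ell^\infty)\times A(G;\ell^\infty)\cong A(G)\times A(G;\ell^\infty).
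\end{equation}

From now on an \emph{algebra} is a graded-commutative real algebra, concentrated in degrees at least $2$, with a seminorm in each degree. Boundedness of maps is meant degree by degree, and isomorphisms are bounded with bounded inverse. We say that $A$ is a \emph{factor} of $B$ if $B\cong A\times A'$ for some algebra $A'$.

\begin{lm}\label{factor}
Let $j\colon A\to B$ and $p\colon B\to A$ be bounded graded linear maps. Suppose that $p$ is multiplicative, that $pj=\id$, and that $j(a)\cup b=j(a\cup p(b))$ for all $a,b$. Then $B\cong A\times\ker p$, with first component $p$.
\end{lm}
\begin{proof}
The last identity gives $j(a)\cup j(a')=j(a\cup a')$ and $j(A)\cup\ker p=0$. Hence $(a,b)\mapsto j(a)+b$ is a homomorphism $A\times\ker p\to B$. Its inverse is $b\mapsto(p(b),b-jp(b))$.
\end{proof}

In degree $2$ we need to choose cocycles linearly. Let $G$ have a fixed finite generating set, and fix $g_1,\dots,g_m\in G$ giving a basis of $\HH_1(G;\mathbb Q)$. We identify a function $\varphi\colon G\to V$ with the invariant cochain $(x,y)\mapsto\varphi(x^{-1}y)$. Every $a\in A^2(G;V)$ is the class of $\delta\bar\varphi_a$ for a unique homogeneous quasi-morphism $\bar\varphi_a$ vanishing on the $g_i$, and $\|\delta\bar\varphi_a\|_\infty\leq4\|a\|_\infty$.

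Every $g\in G$ has a non-zero power which is a product of powers of the $g_i$ and of commutators, so $\|\bar\varphi_a(g)\|\leq C_g\|a\|_\infty$. Let $\varphi_a$ be zero on the generators and their inverses, and equal to $\bar\varphi_a$ elsewhere. We call $\delta\varphi_a$ the \emph{preferred cocycle} of $a$. It is a bounded linear function of $a$.

\subsection{A projection formula}

A \emph{$G$-complex} is the real chain complex $D$, with the $\ell^1$ norm, of a semi-simplicial $G$-set endowed with an equivariant semi-simplicial map $\iota$ to $G^{\bullet+1}$. In particular $G$ acts freely on the simplices. One example is the direct sum of the complexes $\CC_\bullet(P)$, where $P$ ranges over the left cosets of a family of subgroups. We call this a \emph{coset complex}; $\CC_\bullet(G)$ is a special case.

An equivariant chain map between $G$-complexes is \emph{almost bounded} if it is bounded in each degree $n\geq2$. Such a map pulls back bounded invariant cocycles of degree at least $2$, and bounded cohomology classes of degree at least $3$.

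\begin{lm}\label{cone}
Let $D$ be a $G$-complex and $D'$ a coset complex.
\begin{itemize}
\item[(i)] Let $f_n\colon D_n\to D_n'$, $n=0,1$, be equivariant, with $\partial f_1=f_0\partial$ and with $f_1\partial$ bounded. Then $f_0,f_1$ extend to an almost bounded map.
\item[(ii)] If two almost bounded maps $D\to D'$ agree in degree $0$ and have bounded difference in degree $1$, then there is a bounded equivariant homotopy between them.
\end{itemize}
\end{lm}
\begin{proof}
By coning in each summand, every cycle of positive degree in $D'$ bounds a chain of no larger norm. Use such fillings to define the extension, or the homotopy, by induction on the degree, on one simplex in each orbit.
\end{proof}

\begin{lm}\label{proj}
Let $D$ be a $G$-complex and let $f\colon\CC_\bullet(G)\to D$ be almost bounded. Let $\alpha$ and $\beta$ be bounded invariant $V$-valued cocycles on $D$ and on $\CC_\bullet(G)$ respectively, with $\deg\alpha\geq2$. Then
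$$[f^*\alpha\cup\beta]=[f^*(\alpha\cup\iota^*\beta)]\in\HH_b^\bullet(G;V).$$
\end{lm}
\begin{proof}
Let $W=(D/D_{\leq1})\otimes\CC_\bullet(G)$, with the $\ell^1$ norm and the diagonal action. Let $K$ be the kernel of the map $W\to D/D_{\leq1}$ given by the augmentation of $\CC_\bullet(G)$. For a simplex $\sigma$ of $D$, let $v_\sigma$ be the first vertex of $\iota\sigma$, and put
$$k_0\big(\sigma\otimes(x_0,\dots,x_n)\big)=(-1)^{\deg\sigma}\,\sigma\otimes(v_\sigma,x_0,\dots,x_n).$$
On $K$ we have $\partial k_0+k_0\partial=\id+\nu$, where $\nu$ is a bounded chain map that lowers the degree of the first factor. Thus $\nu$ is nilpotent in each total degree, and $k=k_0(\id+\nu)^{-1}$ is a bounded equivariant contraction of $K$.

Let $\Delta$ denote the Alexander--Whitney diagonal and consider the chain map
$$u=(f\otimes\id)\Delta-(\id\otimes\iota)\Delta f\colon\CC_\bullet(G)\to W.$$
It is bounded, because $f_0$ and $f_1$ do not contribute to it. Both of its terms become $f$ after the augmentation, so $u$ takes values in $K$ and $u=\partial ku+ku\partial$. Evaluating the cocycle $\alpha\otimes\beta$ on this identity gives
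$$f^*\alpha\cup\beta-f^*(\alpha\cup\iota^*\beta)=\delta\big((\alpha\otimes\beta)\circ ku\big),$$
and the primitive on the right is bounded and invariant.
\end{proof}

\subsection{Negatively curved manifolds and forms}

The same argument works for forms, with a partition of unity in place of the vertex $v_\sigma$.

\begin{proof}[Proof of Theorem \ref{forms}]
Identify $\Gamma=\pi_1(M)$ with an orbit in $\widetilde M$ and write $[x_0,\dots,x_i]$ for straight simplices. Their volume is bounded for each $i\geq2$ \cite{IY}. Let $E^{i,j}$ be the space of equivariant maps $\eta\colon\Gamma^{j+1}\to\Omega^i(\widetilde M)$ such that $\eta$ and $d\eta$ are uniformly bounded. For $i\geq2$, the cochain
$$J\eta(x_0,\dots,x_{i+j})=\int_{[x_0,\dots,x_i]}\eta(x_i,\dots,x_{i+j})$$
is bounded and invariant. By Stokes' Theorem, $\delta J\eta=Jd\eta+(-1)^iJ\delta\eta$.

Let $(h_\gamma)_{\gamma\in\Gamma}$ be a partition of unity formed by the translates of a compactly supported smooth function. For $j\geq1$ set $K\eta(x_1,\dots,x_j)=\sum_\gamma h_\gamma\,\eta(\gamma,x_1,\dots,x_j)$, so that $K\eta\in E^{i,j-1}$. Suppose that $d\eta=0$ and $\delta\eta=0$. Then $\delta K\eta=\eta$. Hence $\eta'=(-1)^{i+1}dK\eta\in E^{i+1,j-1}$ is again killed by $d$ and $\delta$, and $J\eta-J\eta'=(-1)^i\delta JK\eta$.

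Let $\omega$ be a bounded cocycle representing $\alpha$ and start from $\eta=\omega\cdot\psi$, for which $J\eta=c_\psi\cup\omega$. After $k$ steps we reach an element with $j=0$ killed by $d$ and $\delta$, that is, a closed form $\xi$ on $M$. Thus $[c_\psi]\cup\alpha=[c_\xi]=\hat I_b([\xi])$. Applying the comparison map gives $[\xi]=[\psi]\cup c(\alpha)$.
\end{proof}

\subsection{Stable paths in hyperbolic groups}

From now on $\Gamma$ is a non-elementary torsion-free hyperbolic group. We use standard facts on quasi-geodesics and cyclic subgroups from \cite{BH,CDP}. The words \emph{bounded} and \emph{uniform} refer to constants that do not depend on the points or paths considered.

\begin{prop}\label{paths}
There are a finite generating set $S$ of $\Gamma$ with $1\in S$, and edge paths $q(x,y)$ from $x$ to $y$ in the Cayley graph $\G$ of $(\Gamma,S)$, such that:
\begin{itemize}
\item[(i)] $q(gx,gy)=gq(x,y)$, and $q(y,x)$ is the reverse of $q(x,y)$;
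\item[(ii)] the paths $q(x,y)$ are embedded uniform quasi-geodesics;
\item[(iii)] the cellular cycles $q(x,y)+q(y,z)+q(z,x)$ have bounded $\ell^1$ norm.
\end{itemize}
\end{prop}

Mineyev \cite{Min} constructed rational chains with property (iii), but we need actual paths. These are closely related to the stable cylinders of Rips and Sela \cite{RS}, whose global version was obtained for residually finite hyperbolic groups by Petyt, Spriano and Zalloum \cite{PSZ}. We give a direct proof. The separate treatment of periodic segments follows Krieger's marker lemma \cite{Kri}, and the saturation in Step 2 is similar to the one used for coverings in \cite{LS}.

\begin{proof}
Fix a word metric $d$ and an integer $\kappa\geq1$ such that the Gromov products satisfy
$$(x|y)_v\geq\min\{(x|z)_v,(z|y)_v\}-\kappa.$$
We often use the identity $(x|y)_v+(x|v)_y=d(v,y)$. Let $L\geq1000\kappa$ be an even integer, to be fixed in Step 1. A \emph{segment} is a pair $w=(a,b)$ with $d(a,b)=L$, and we put $\bar w=(b,a)$. It is \emph{rigid} if no $g\neq1$ moves both $a$ and $b$ by at most $300\kappa$. There are finitely many orbits of segments.

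\medskip\noindent\emph{Step 1: non-rigid segments.}
Suppose that $g\neq1$ moves $a$ and $b$ by at most $300\kappa$. Then $h=a^{-1}ga$ and $h'=b^{-1}gb$ lie in a finite set independent of $L$. Given $h$ and $h'$, the element $a^{-1}b$ lies in a fixed right coset of the centralizer of $h$, which is a maximal cyclic subgroup. Choose representatives for the finitely many conjugacy classes of these subgroups, and call their left cosets \emph{lines}. Then any geodesic $[a,b]$ lies within distance $K_0$ of a line, with $K_0$ independent of $L$.

The $K_0$-neighbourhoods of two distinct lines intersect in a set of bounded diameter. Fix $L$ so that $L-1$ exceeds this bound. Comparing consecutive subsegments of length $L$, we see that a geodesic containing no rigid segment lies within bounded distance of a single line.

\medskip\noindent\emph{Step 2: saturated shadows.}
Put $\Sh_r(a,b)=\{y\mid(a|y)_b\leq r\}$. Let $w=(a,b)$ be rigid. A translate $w'=(a',b')$ of $w$ \emph{follows} $w$ if
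$$(a|b')_{a'}\leq2\kappa\quad\text{and}\quad d(a,b')\geq L+10\kappa.$$
Let $B(w)$ be the smallest set containing $\Sh_0(w)$ with the following property: if $w'$ follows $w$ and $\Sh_{4\kappa}(w')$ meets $B(w)$, then $\Sh_{4\kappa}(w')\subset B(w)$. We claim that
\begin{equation}\label{shadow}
B(w)\subset\Sh_\kappa(w).
\end{equation}
In this step $|x|=d(a,x)$, and Gromov products without a subscript are based at $a$.

If $w'$ follows $w$ and $y\in\Sh_{4\kappa}(w')$, then $(a|a')_{b'}\geq L-2\kappa$ forces $(a|y)_{b'}\leq5\kappa$, that is,
\begin{equation}\label{tip}
(y|b')\geq|b'|-5\kappa.
\end{equation}
Next, distinct segments $w',w''$ following $w$ satisfy $d(b',b'')>30\kappa$. Indeed, we have $0\leq|a'|-|b'|+L\leq4\kappa$ and $(a'|b')\geq|a'|-2\kappa$, and likewise for $w''$. So $d(b',b'')\leq30\kappa$ would give $(a'|a'')\geq\min\{|a'|,|a''|\}-4\kappa$ and $d(a',a'')\leq42\kappa$, against rigidity.

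Call \emph{chain} a sequence of distinct segments $w_i=(a_i,b_i)$, $1\leq i\leq k$, following $w$, in which $\Sh_{4\kappa}(w_i)$ meets $\Sh_{4\kappa}(w_{i+1})$. By \eqref{tip}, $(b_i|b_{i+1})\geq\min\{|b_i|,|b_{i+1}|\}-6\kappa$. We show by induction on $k$ that
\begin{equation}\label{chain}
|b_1|=\min_i|b_i|\quad\Longrightarrow\quad(b_1|b_k)\geq|b_1|-8\kappa.
\end{equation}
For $k\geq2$, let $j$ minimize $|b_j|$ among the indices $2,\dots,k$. By induction, $(b_j|b_2)$ and $(b_j|b_k)$ are at least $|b_j|-8\kappa$. Therefore $(b_1|b_j)\geq|b_1|-9\kappa$, and
$$30\kappa<d(b_1,b_j)\leq|b_j|-|b_1|+18\kappa.$$
So $|b_j|>|b_1|+12\kappa$, and
$$(b_1|b_k)\geq\min\{(b_1|b_2),(b_2|b_j),(b_j|b_k)\}-2\kappa\geq|b_1|-8\kappa.$$

Now let $y\in B(w)\setminus\Sh_0(w)$. There are a chain and a point $y'\in\Sh_0(w)$ with $y'\in\Sh_{4\kappa}(w_1)$ and $y\in\Sh_{4\kappa}(w_k)$. If $|b_j|$ is minimal in the chain, then \eqref{tip} and \eqref{chain} show that $(y|b_j)$ and $(y'|b_j)$ are at least $|b_j|-9\kappa\geq L+\kappa$. Hence $(y|y')\geq L$. Since $(y'|b)=L$, we get $(y|b)\geq L-\kappa$, which is \eqref{shadow}.

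\medskip\noindent\emph{Step 3: markers.}
Let $\M(x,y)$ be the set of rigid segments $w$ with $y\in B(w)$ and $x\in B(\bar w)$. It contains every rigid segment lying, in the right order, on a geodesic from $x$ to $y$. By \eqref{shadow}, each $(a,b)\in\M(x,y)$ satisfies $(x|b)_a\leq\kappa$ and $(a|y)_b\leq\kappa$. It follows that $(x|y)_u\leq2\kappa$ when $u$ is $a$, $b$ or a midpoint between them. For any two points with this property,
\begin{equation}\label{near}
(x|y)_u,\ (x|y)_{u'}\leq2\kappa\quad\Longrightarrow\quad d(u,u')\leq|d(x,u)-d(x,u')|+6\kappa.
\end{equation}

We claim that only boundedly many $(a,b)\in\M(x,y)\setminus\M(x,z)$ satisfy $d(x,b)\leq(y|z)_x$. By \eqref{near}, it is enough to exclude two such segments $w,w'$ in the same orbit with $d(x,b')\geq d(x,b)+12\kappa$. Note that $y\in B(w)$ and $z\notin B(w)$.

From $d(x,a)\leq d(x,b)-L+2\kappa$ we get $d(a,b')\geq L+10\kappa$ and
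$$(x|a)_{a'}\geq d(x,a')-d(x,a)\geq10\kappa.$$
As $(x|b')_{a'}\leq\kappa$, this forces $(a|b')_{a'}\leq2\kappa$. So $w'$ follows $w$. Moreover,
$$(b'|z)_x\geq\min\{(b'|y)_x,(y|z)_x\}-\kappa\geq d(x,b')-3\kappa,$$
so $(x|z)_{b'}\leq3\kappa$. Since $(x|a')_{b'}\geq L-\kappa$, we get $(a'|z)_{b'}\leq4\kappa$. Thus $y$ and $z$ both lie in $\Sh_{4\kappa}(w')$, which contradicts the definition of $B(w)$.

\medskip\noindent\emph{Step 4: thinning the markers.}
Being torsion-free, $\Gamma$ acts freely on unordered pairs of points. So we can choose equivariantly a midpoint $m(w)=m(\bar w)$ of each segment.

If $w,w'\in\M(x,y)$ have midpoints at distance at most $100\kappa$, then \eqref{near} gives $d(a,a')\leq108\kappa$ and $d(b,b')\leq108\kappa$. In this situation $w'=gw$ implies $g=1$. Also $w'=g\bar w$ is impossible: $g^2$ would move $a$ and $b$ by at most $216\kappa$, so $g^2=1$ and $g=1$, giving $a'=b$.

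Go through the orbits of unordered rigid segments in a fixed order. Keep an element of $\M(x,y)$ unless its midpoint is within $100\kappa$ of the midpoint of an element kept earlier. By the previous paragraph, the kept midpoints are more than $100\kappa$ apart. For $x\neq y$, list them by distance from $x$ and add the endpoints, obtaining
$$x=u_0,u_1,\dots,u_k=y.$$
Exchanging $x$ and $y$ reverses this sequence. Every rigid segment on a geodesic $[x,y]$ is within bounded distance of some $u_i$. So, by Step 1, any two consecutive points $u_i,u_{i+1}$ lie within a bounded distance $K_1$ of a common line.

Whether $w$ is kept depends only on the elements of $\M(x,y)$ within bounded distance of $w$. By Step 3, the sequences for $(x,y)$ and for $(x,z)$ therefore differ by boundedly many points in the ball of radius $(y|z)_x$ about $x$.

\medskip\noindent\emph{Step 5: the paths.}
Let $S$ consist of $1$ and of one element from each pair $\{g,g^{-1}\}$ with $0<d(1,g)\leq K_3$, where $K_3$ is large. In particular each line, ordered by a generator of its cyclic group, becomes an embedded edge path in $\G$.

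Let $u\neq u'$ lie within $K_1$ of a line. If $d(u,u')\leq K_3$, join them by an edge. Otherwise, take the interval of the line between points closest to $u$ and $u'$. It stays within a distance $K_2$ of $[u,u']$, with $K_2$ independent of $K_3$. Shorten it by a bounded amount, so that it stays at distance at least $2K_2+7\kappa$ from $u$ and $u'$, and join its ends to $u$ and $u'$ by edges. This is possible if $K_3$ is large. We make these choices equivariantly on unordered pairs.

Let $q(x,y)$ be the concatenation of the paths joining $u_i$ to $u_{i+1}$, and let $q(x,x)$ be constant. By \eqref{near}, each interior vertex $v$ of the path from $u_i$ to $u_{i+1}$ satisfies $d(x,u_i)<d(x,v)<d(x,u_{i+1})$. Properties (i) and (ii) follow.

By Step 4, all but boundedly many of the joining paths cancel in $q(x,y)+q(y,z)+q(z,x)$. What remains is a cycle made of boundedly many edges and intervals of lines. For a line $P$, closest point projection induces a chain map from $\G$ to $P$. It kills cycles, fixes the intervals of $P$, and sends edges and intervals of other lines to chains of bounded norm. Hence the sum of the remaining intervals of $P$ has bounded norm. This proves (iii).
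\end{proof}

\section{Proof of the Main Theorem}

We fix $S$, $\G$ and $q$ as in Proposition \ref{paths}.

For a free group $F$ with a given basis, we will use the following idempotent chain map $\tau\colon\CC_\bullet(F)\to\CC_\bullet(F)$. It is the identity in degree $0$ and zero in degrees at least $2$. In degree $1$ it is $\tau(x,y)=\sum_i\langle x_{i-1},x_i\rangle$, where $x_0,\dots,x_k$ is the geodesic from $x$ to $y$ in the Cayley tree.

\subsection{Splitting off ordinary cohomology}

Let $R\subset\CC_\bullet(\Gamma)$ be spanned by the tuples of diameter at most $\rho$. For large $\rho\geq K_3$ the Rips complex is contractible, so $R$ is a free resolution of $\R$ of finite type. Its invariant cochains are all bounded and compute $\HH^\bullet(\Gamma;V)$. Restriction to $R$ induces the comparison map.

Following \cite{Min}, we define an almost bounded map $\mu\colon\CC_\bullet(\Gamma)\to R$. Put $\mu_0=\id$ and $\mu_1(x,y)=\sum_i\langle x_{i-1},x_i\rangle$, where the $x_i$ are the vertices of $q(x,y)$. For a $2$-simplex $\sigma$, the cycle $\mu_1\partial\sigma$ has boundedly many simplices and bounded norm. Any cycle of positive degree in $R$ with these two properties bounds a chain with the same two properties, because the components of its support belong to finitely many orbits. So we can define $\mu_n$ by induction on $n$.

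\begin{prop}\label{split}
We have $\HH_b^{>0}(\Gamma)\cong\HH^{\geq2}(\Gamma)\times A(\Gamma)$, with first component the comparison map.
\end{prop}
\begin{proof}
Recall that $\HH^1_b(\Gamma)=0$. Let $p$ be the comparison map. Choose linearly a cocycle on $R$ in each class of the finite-dimensional space $\HH^{\geq2}(\Gamma)$, and define $j$ by pulling it back along $\mu$. As $\mu|_R$ is equivariantly homotopic to the identity, $pj=\id$. Lemma \ref{proj} gives $j(a)\cup b=j(a\cup p(b))$, so Lemma \ref{factor} applies.
\end{proof}

\subsection{The free group gives a factor of \texorpdfstring{$A(\Gamma)$}{A(Gamma)}}

Let $(H_i)_{i\in I}$ be subgroups of a group $G$, all identified with one finitely generated free group $F$, where $I$ is a point or is countably infinite. Let $D$ be their coset complex. The map $\tau$ acts on each summand $\CC_\bullet(P)$ of $D$.

\begin{lm}\label{sub}
Suppose that $f_1\colon\CC_1(G)\to D_1$ is equivariant, that $\partial f_1=0$, that $f_1\partial$ is bounded, and that
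$$f_1(x,y)=\langle x,y\rangle-\tau(x,y)\in\CC_1(P)$$
whenever $x,y$ lie in one of the cosets $P$. Then $A(F;\ell^\infty(I))$ is a factor of $A(G)$.
\end{lm}
\begin{proof}
Bounded invariant real cochains on $D$ are the same as bounded invariant $\ell^\infty(I)$-valued cochains on $\CC_\bullet(F)$. So $p=\iota^*$ is an algebra map $A(G)\to A(F;\ell^\infty(I))$.

By Lemma \ref{cone}, $f_0=0$ and $f_1$ extend to an almost bounded map $f\colon\CC_\bullet(G)\to D$, and $f\iota$ is boundedly homotopic to $\id-\tau$. Let $j=f^*$, applied to preferred cocycles in degree $2$. Since $F$ is free, invariant cocycles on $D$ of degree at least $2$ have invariant (possibly unbounded) primitives. Thus $j$ takes values in $A(G)$. As $\tau$ vanishes in these degrees, $pj=\id$. We conclude by Lemmas \ref{proj} and \ref{factor}.
\end{proof}

\begin{prop}\label{down}
For every finitely generated free group $F$, the algebra $A(F;\ell^\infty)$ is a factor of $A(\Gamma)$.
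\end{prop}
\begin{proof}
Let $H$ be the free group on a letter $t$ and on letters $u_s,v_s$, where $s$ ranges over a basis of $F$. For $i\geq1$, let $H_i<H$ be the image of $F$ under the embedding $s\mapsto u_st^iv_s$. Call the words $(u_st^iv_s)^{\pm1}$ \emph{codewords}. Their occurrences along a geodesic in the Cayley tree of $H$ have no edges in common. A \emph{block} of the geodesic is a maximal string of consecutive codewords with the same $i$. Its endpoints $a,b$ lie in a coset $P$ of $H_i$.

Let $f_1(x,y)$ be the sum of the cycles $\langle a,b\rangle-\tau(a,b)\in\CC_1(P)$ over the blocks of $[x,y]$. For a triangle, the terms $\langle a,b\rangle$ in $f_1\partial$ cancel along the legs of the tripod, with boundedly many exceptions. The terms coming from $\tau$ correspond to single codewords, and they cancel except for the at most three codewords that cross the centre. If $x\neq y$ lie in a coset of $H_i$, then $[x,y]$ is a single block. By Lemma \ref{sub}, $A(F;\ell^\infty)$ is a factor of $A(H)$.

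It remains to show that $A(H)$ is a factor of $A(\Gamma)$. We use two published results.
\begin{itemize}
\item The group $\Gamma$ contains hyperbolically embedded free subgroups of every finite rank \cite[Theorem 2.24]{DGO}. So we may assume that $H$ is hyperbolically embedded in $\Gamma$.
\item If $Z$ is a normed $\Gamma$-module, then every antisymmetric quasi-cocycle $\theta\colon H\to Z$ extends to a quasi-cocycle on $\Gamma$ \cite[Theorem 1.4]{HO}. Here \emph{quasi-cocycle} means that $\theta(gh)-\theta(g)-g\theta(h)$ is bounded, and \emph{antisymmetric} means that $\theta(h^{-1})=-h^{-1}\theta(h)$.
\end{itemize}
Let $Z$ be the module of $1$-cycles of the coset complex of $H<\Gamma$, and let $\theta(h)=\langle1,h\rangle-\tau(1,h)$. Extend $\theta$ to $\Gamma$ and put $f_1(x,y)=x\,\theta(x^{-1}y)$. Lemma \ref{sub} applies again.
\end{proof}

\subsection{\texorpdfstring{$\Gamma$}{Gamma} gives a factor of the algebra of a free group}

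Let $F$ now be the free group on $S$ and let $\pi\colon F\to\Gamma$ be the natural map. Denote by $t$ the basis element with $\pi(t)=1$. The Cayley tree of $F$ is the universal covering of $\G$.

Let $\overline\CC$ be the $\Gamma$-complex with basis $F^{n+1}/\ker\pi$ in degree $n$. It is the chain complex of the nerve of the fundamental groupoid of $\G$, based at the vertices. In particular its $1$-simplices are the reduced edge paths in $\G$. Invariant cochains on $\overline\CC$ and on $\CC_\bullet(F)$ are the same. We also write $\pi$ for the induced map $\overline\CC\to\CC_\bullet(\Gamma)$. The map $\tau$ descends to $\overline\CC$, where it sends a path to its cellular chain.

An \emph{arc} is a subpath of some $q(x,y)$, and a \emph{piece} is an arc or a single edge. A simplex of $\overline\CC$ or of $\CC_\bullet(F)$ has \emph{complexity} at most $m$ if each of its edges, seen as a reduced path in $\G$, is a concatenation of at most $m$ pieces. The \emph{size} of a chain is the least integer that bounds its norm, the number of its simplices, and their complexities.

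\begin{lm}\label{arcs}
\begin{itemize}
\item[(i)] If $\gamma$ is a reduced path from $x$ to $y$ of complexity at most $m$, then $\|\tau(\gamma)-\tau(q(x,y))\|_1$ is bounded in terms of $m$.
\item[(ii)] The intersection of two pieces has boundedly many components.
\end{itemize}
\end{lm}
\begin{proof}
We identify paths with their cellular chains. By Proposition \ref{paths}(iii), it is enough to prove (i) for a piece, and the case of an edge is clear. If $q(x',y')$ is the concatenation $\gamma_1\gamma\gamma_2$, then
$$\big(\gamma_1-q(x',x)\big)+\big(\gamma-q(x,y)\big)+\big(\gamma_2-q(y,y')\big)$$
has bounded norm. The three terms have bounded coefficients. By the Morse lemma, their supports overlap only within bounded distance of $x$ and $y$. So each term has bounded norm.

For (ii), take two arcs, and let $x,y$ be the first and last vertices of one that lie on the other. By (i), the two subarcs from $x$ to $y$ share all but boundedly many edges.
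\end{proof}

\begin{lm}\label{fill}
For all $n\geq1$ and $m$ there is an $m'$ with the following property. If $z$ is an $n$-cycle in $\overline\CC$ or in $\CC_\bullet(F)$, of size at most $m$ and with $\tau(z)=0$, then $z$ bounds a chain of size at most $m'$.
\end{lm}
The condition $\tau(z)=0$ is automatic for $n\geq2$, and it is always automatic in $\CC_\bullet(F)$.
\begin{proof}
Write each edge of each simplex of $z$ as a concatenation of at most $m$ pieces. Let $Y$ be the union of these pieces and of the vertices of $z$, in $\G$ or in the tree. Mark the vertices of $z$, the endpoints of the pieces, and the endpoints of the components of their pairwise intersections. By Lemma \ref{arcs}(ii), the marked points give $Y$ the structure of a graph with boundedly many vertices and edges. Each of these edges is a piece.

The simplices with marked vertices whose edges are paths in $Y$ form the nerve of the fundamental groupoid of $Y$. Their chain complex contains $z$ and has the homology of $Y$. This homology vanishes in degrees at least $2$, and $\tau$ detects it in degree $1$. So $z$ bounds in this complex.

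Up to isomorphism there are finitely many possibilities for the graph $Y$ together with the support of $z$. In each case, fix fillings for a basis of the space of boundaries supported there, and extend linearly. This gives $m'$.
\end{proof}

Next we cut every word into pieces, in a way that is nearly compatible with concatenation.

\begin{lm}\label{cut}
One can assign to each reduced path $\gamma$ in $\G$ a set of cut points dividing it into pieces, equivariantly and compatibly with reversal, so that:
\begin{itemize}
\item[(i)] if $\gamma=\gamma'\gamma''$, then the cut points of $\gamma$ are those of $\gamma'$ and $\gamma''$, with boundedly many exceptions;
\item[(ii)] the number of cut points is bounded in terms of the complexity of $\gamma$.
\end{itemize}
\end{lm}
\begin{proof}
By the local-to-global principle, there is an $\ell\geq1$ such that the paths whose subpaths of length at most $\ell$ are all arcs are uniform quasi-geodesics. We apply two tests to the edges of $\gamma$.

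An edge fails the first test if it lies in a subpath of $\gamma$ of length at most $\ell$ which is not an arc. The other edges form maximal subpaths, which we call \emph{runs}. These are uniform quasi-geodesics. An edge of a run from $x$ to $y$ fails the second test if $q(x,y)$ does not cross it in the same direction. Cut $\gamma$ at the endpoints of all edges that fail a test. Since $q(x,y)$ is embedded, consecutive edges that pass both tests form an arc.

Consider a run from $x$ to $y$ and a subpath of it from $x'$ to $y'$. The chain
$$q(x,y)-q(x,x')-q(x',y')-q(y',y)$$
has bounded norm. The paths $q(x,x')$ and $q(y',y)$ meet the subpath only near its ends, and a run crosses each edge boundedly many times. So on this subpath, testing against $q(x,y)$ and testing against $q(x',y')$ give the same result for all but boundedly many edges.

Now let $\gamma=\gamma'\gamma''$. The first test gives the same result in $\gamma$ and in $\gamma'$, except on the last $\ell$ edges of $\gamma'$. After deleting those edges, the runs of $\gamma'$ are runs of $\gamma$, except possibly for the last one. That one is a subpath both of a run of $\gamma$ and of a run of $\gamma'$, so the previous paragraph applies to it. The same holds for $\gamma''$, which proves (i).

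All edges of an arc pass the first test. By Lemma \ref{arcs}(i), boundedly many fail the second. So (ii) follows from (i).
\end{proof}

We now define two equivariant chain maps
$$e\colon\CC_\bullet(F)\to\CC_\bullet(F),\qquad r\colon\CC_\bullet(\Gamma)\to\overline\CC.$$
Let $x=x_0,\dots,x_k=y$ be the endpoints and the cut points of the geodesic from $x$ to $y$ in the tree. Put
$$e_0=\id,\qquad e_1(x,y)=\sum_i\langle x_{i-1},x_i\rangle.$$
For $x,y\in\Gamma$, regard $q(x,y)$ as a single $1$-simplex of $\overline\CC$ and put
$$r_0=0,\qquad r_1(x,y)=q(x,y)-\tau(q(x,y)).$$
For a $2$-simplex $\sigma$, the cycle $e_1\partial\sigma$ has bounded size, by Lemma \ref{cut}(i) applied at the centre of the tripod. The cycle $r_1\partial\sigma$ has bounded size by Proposition \ref{paths}(iii), and it is killed by $\tau$. By Lemma \ref{fill} and induction, $e$ and $r$ extend so that in each degree $n\geq2$ they send all simplices to chains of bounded size. In particular they are almost bounded.

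Call an invariant $V$-valued cochain on $\CC_\bullet(F)$ \emph{tame} if, for every $m$, it is bounded on the simplices of complexity at most $m$. Tame cochains are closed under coboundary and cup product. For bounded invariant cocycles, write $\beta\sim\beta'$ if $\beta-\beta'$ has a tame primitive. This relation is compatible with cup products.

\begin{lm}\label{relations}
\begin{itemize}
\item[(i)] If $\beta\sim\beta'$ have degree at least $3$, then $[e^*\beta]=[e^*\beta']$ and $[r^*\beta]=[r^*\beta']$ in bounded cohomology.
\item[(ii)] If $\beta$ is a bounded invariant cocycle on $\CC_\bullet(F)$ of degree at least $2$, then $e^*\beta\sim\beta\sim\pi^*r^*\beta$.
\item[(iii)] The map $r^*\pi^*$ is the identity on $A^n(\Gamma;V)$ for $n\geq3$.
\end{itemize}
\end{lm}
\begin{proof}
Part (i) holds because $e^*$ and $r^*$ send tame cochains of degree at least $2$ to bounded ones.

For (ii), let $u$ be either the chain map $e-\id$ on $\CC_\bullet(F)$ or the chain map $r\pi+\tau-\id$ on $\overline\CC$. It vanishes in degree $0$. The size of $u(\sigma)$ is bounded in terms of the degree and the complexity of $\sigma$. In degree $1$, this follows from Lemma \ref{cut}(ii) for the first map. For the second it follows from Lemma \ref{arcs}(i), because for a path $\gamma$ from $x$ to $y$
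$$u(\gamma)=(\id-\tau)\big(q(x,y)-\gamma\big).$$
In both cases $\tau u=0$.

Put $h_0=0$. On one simplex $\sigma$ in each orbit, let $h_n(\sigma)$ be a filling of least size of $u(\sigma)-h_{n-1}\partial\sigma$. By Lemma \ref{fill}, its size is bounded in terms of $n$ and the complexity of $\sigma$. Thus $\beta\circ h$ is a tame primitive of $u^*\beta$. As $\tau^*\beta=0$, this proves (ii).

For (iii), note that $\pi r+\mu$ is the identity of $\CC_\bullet(\Gamma)$ in degrees $0$ and $1$. By Lemma \ref{cone}, it is boundedly homotopic to the identity. If $\alpha$ represents an exact class of degree $n\geq3$, then $\alpha|_R$ has an invariant primitive $\eta$, which is necessarily bounded. So $\mu^*\alpha$ has the bounded primitive $\mu^*\eta$, and $[r^*\pi^*\alpha]=[\alpha]$.
\end{proof}

\begin{prop}\label{up}
The algebra $A(\Gamma;V)$ is a factor of $A(F;V)$.
\end{prop}
\begin{proof}
We apply Lemma \ref{factor} to
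$$j=e^*\pi^*\colon A(\Gamma;V)\to A(F;V),\qquad p=r^*\colon A(F;V)\to A(\Gamma;V).$$
The map $p$ takes values in the exact classes because $\HH^{\geq2}(F;V)=0$. In degree $2$ both maps are applied to preferred cocycles. These are defined using the generating set $S$ for both groups. For $F$, we take as the elements $g_i$ the letter $t$ and the words $st$, where $s\neq t$ ranges over the basis.

Let $\alpha$ represent $a\in A(\Gamma;V)$ and let $\beta,\beta'$ represent $b,b'\in A(F;V)$, using preferred cocycles in degree $2$. By Lemma \ref{relations}(ii),
$$\beta\cup\beta'\sim\pi^*(r^*\beta\cup r^*\beta').$$
Applying $r^*$ and using parts (i) and (iii) of that lemma, we get $p(b\cup b')=p(b)\cup p(b')$. Next, Lemma \ref{proj} for the map $e$, followed by parts (i) and (ii), gives
$$j(a)\cup b=[e^*(\pi^*\alpha\cup\beta)]=[e^*\pi^*(\alpha\cup r^*\beta)]=j(a\cup p(b)).$$
If $a$ has degree at least $3$, then Lemma \ref{relations} also gives
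$$pj(a)=[r^*e^*\pi^*\alpha]=[r^*\pi^*\alpha]=a.$$

Finally, let $a$ have degree $2$. Then $b=j(a)$ is the class of $\delta\chi$, where $\chi=\varphi_a\circ\pi\circ e_1$. Arcs are embedded, so they contain no edge labelled $t$. Hence the powers of $t$ and of $st$ are cut into single edges, and $\chi$ vanishes on them. It follows that the homogenization of $\chi$ is $\bar\varphi_b$, and that $\varphi_b-\chi$ is bounded.

Now $\varphi_b$ vanishes on single edges, and $q(x,y)$ is cut into boundedly many pieces. Therefore
$$\varphi_b\big(r_1(x,y)\big)=\varphi_b\big(q(x,y)\big)=\chi\big(q(x,y)\big)+O(1)=\varphi_a(x,y)+O(1).$$
So $p(b)=[\delta(\varphi_b\circ r_1)]=a$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Main Theorem]
Let $F$ be as in Proposition \ref{up} and put $U=A(F;\ell^\infty)$. By Proposition \ref{down} we can write $A(\Gamma)\cong U\times X$, so \eqref{swindle} gives
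$$A(\Gamma)\cong U\times U\times X\cong U\times A(\Gamma).$$
By Proposition \ref{up} with $V=\ell^\infty$ we can write $U\cong A(\Gamma;\ell^\infty)\times Y$, so \eqref{swindle} gives
$$U\cong A(\Gamma)\times A(\Gamma;\ell^\infty)\times Y\cong A(\Gamma)\times U.$$
Hence $A(\Gamma)\cong U$.

Let $\Gamma'$ be another non-elementary torsion-free hyperbolic group. By Proposition \ref{down}, $U$ is also a factor of $A(\Gamma')$. As above,
$$A(\Gamma')\cong U\times A(\Gamma')\cong A(\Gamma)\times A(\Gamma').$$
Exchanging the two groups, we get $A(\Gamma)\cong A(\Gamma')$. Taking $\Gamma'=F_2$ and using Proposition \ref{split} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{low}]
Write $V[n]$ for the space $V$ placed in degree $n$, with zero product. By hypothesis, $\HH^{\geq2}(\Gamma)$ is a finite product of copies of $\R[2]$ and $\R[3]$. So it suffices to show that $A(F_2)\cong\R[n]\times A(F_2)$ for $n=2,3$.

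We first find a class of positive seminorm in $A^n(F_2)$ which annihilates $A(F_2)$. Let $M$ be a closed orientable hyperbolic $3$-manifold that fibres over the circle with connected fibre $\Sigma$. By the Main Theorem we may look for the class in $A(\pi_1\Sigma)$.

For $n=2$, give $\Sigma$ a hyperbolic metric and take $[c_\xi]$ for an exact form $\xi\neq0$. This class is non-zero \cite{BG}, hence of positive seminorm, because second bounded cohomology is Hausdorff. It annihilates the algebra by Theorem \ref{forms}.

For $n=3$, take the restriction to $\pi_1\Sigma$ of the bounded volume class of $M$, as in \cite{BF}. Its seminorm is positive, since restriction to a normal subgroup with amenable quotient is isometric \cite[Section 8.6]{Mon}. The proof of Theorem \ref{forms} applies unchanged to cochains on $\pi_1M$ that are only $\pi_1\Sigma$-invariant. It ends with a form of degree greater than $3$, which is zero. So this class also annihilates $A(\pi_1\Sigma)$.

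Let $[\omega]\in A^n(F_2)$ be such a class, and choose a bounded functional $\lambda$ with $\lambda([\omega])=1$. Define $j\colon\ell^\infty[n]\to A(F_2;\ell^\infty)$ by $j(v)=[v\,\omega]$. Let $p$ apply $\lambda$ to each coordinate in degree $n$, and let it vanish in other degrees. Then $pj=\id$, and $p$ is multiplicative because products have degree at least $4$.

In each degree at least $2$, the pairs $(\beta,\eta)$ of bounded invariant real cochains with $\delta\beta=0$ and $\delta\eta=\omega\cup\beta$ form a Banach space that maps onto the space of cocycles $\beta$. By the open mapping theorem, we can choose $\eta$ with $\|\eta\|_\infty\leq C\|\beta\|_\infty$. Doing this in each coordinate shows that $j(v)$ annihilates $A(F_2;\ell^\infty)$.

By Lemma \ref{factor} and Proposition \ref{down}, $\ell^\infty[n]$ is a factor of $A(F_2)$. We conclude because $\ell^\infty[n]\cong\R[n]\times\ell^\infty[n]$.
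\end{proof}

\end{document}
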